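\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbb K}
\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}\newcommand{\fs}{\mathfrak s}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ret}{Ret}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

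\begin{document}

\title[Translates of adelic homogeneous measures]{Translates of adelic homogeneous measures associated with observable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a linear algebraic group over $\Q$ and $H$ a connected observable $\Q$-subgroup. R.~Zhang showed that translates of the real orbit of $H$ either diverge or subconverge, up to scalars, to a homogeneous measure. We prove this on $G(\A)/G(\Q)$ for arbitrary adelic translates. The group $H$ may be any torus, its orbit may have infinite volume, and the translates may involve unboundedly many primes. The main new tool is a non-divergence estimate that is uniform over all adelic translates. As an application, we obtain equidistribution of the packets attached to orders in a fixed number field of any degree and signature.
\end{abstract}

\maketitle
\tableofcontents

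\section*{Convention}

Algebraic groups are linear and, like their representations, defined over $\Q$ unless we say otherwise. Put $X_G=G(\A)/G(\Q)$. For connected $G$, let $N_G$ be the smallest normal subgroup such that $G/N_G$ is a torus. It is the semidirect product of a semisimple group and the unipotent radical. Let $G(\A)^+$ be the image in $G(\A)$ of the adelic points of the universal cover of $N_G$. We call $G$ \emph{of simply connected type} if $N_G$ is simply connected.

A subgroup $H\le G$ is \emph{observable} if it is the stabilizer of a rational vector in a representation of $G$, or equivalently if $G/H$ is quasi-affine \cite{Gro}. Then $X_H\to X_G$ is a closed embedding. Normal subgroups and reductive subgroups are observable.

\begin{defi}
An \textbf{adelic triple} $(G,H,H^\circ)$ consists of a connected group $G$, a connected observable subgroup $H$, and an open subgroup $H^\circ\le H(\A)$ of finite index containing $H(\Q)$.
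\end{defi}

The main example is $H^\circ=H(\A)$. If a subgroup $J\le G(\A)$ has a closed orbit $JG(\Q)/G(\Q)$ with a $J$-invariant Radon measure, we denote that measure by $\mu_J$. The measure $\mu_{H^\circ}$ exists by the product formula. We write $[\mu_n]\to[\mu]$ if $a_n^{-1}\mu_n\to\mu$ against $C_c$-functions for some $a_n>0$.

An \emph{adelic norm} $\cN$ on a $\Q$-vector space $V$ consists of a Euclidean norm on $V\otimes\R$ and the $p$-adic norms defined by a $\Z$-lattice in $V$. It induces adelic norms on tensor and exterior powers. The \emph{height} of a rational subspace $E$ of dimension $k$ is $\hgt(E)=\sum_v\log\|w\|_v$, where $w$ spans $\bigwedge^kE$. For $h\in\GL(V)(\A)$, the adelic norm $\cN\circ h$ is $x\mapsto\|h_vx\|_v$.

\begin{defi}
A rational subspace $E$ of dimension $k$, with $0<k<\dim V$, is \textbf{$R$-isolated} if every rational line in $\bigwedge^kV$ other than $\bigwedge^kE$ has height at least $\hgt(E)+R$.
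\end{defi}

\section{Introduction}

We are interested in the limits of $(g_n)_*\mu_{H^\circ}$, where $(G,H,H^\circ)$ is an adelic triple and $g_n\in G(\A)$.

On a real arithmetic quotient, orbits of finite volume were treated by Eskin--Mozes--Shah \cite{EMS}, and divergent diagonal orbits in $\SL_n$ by Shapira--Zheng \cite{SZ1}. Zhang \cite{Zha} settled the case of an arbitrary observable subgroup, and left the adelic question aside. With a fixed finite set of places there are results for reductive $H$ by Richard--Zamojski \cite{RZ} and Shapira--Zheng \cite{SZ2}. The latter paper proposes the adelic extension as a problem.

Adelically, semisimple $H$ are handled by Gorodnik--Oh \cite{GO}; see also \cite{EMMV}. Tori are harder. If $g_n$ is supported at primes tending to infinity, then the translated torus degenerates at no place, and no unipotent invariance is visible in the limit. David--Shapira \cite{DS} treated particular translates of the diagonal torus in $\SL_n$, and David \cite{Dav} treated all translates of it in $\GL_2$. For maximal anisotropic tori one has Duke's theorem and its cubic analogue \cite{ELMV}, and recent preprints \cite{OAI} on totally real fields of prime degree, or primitive of degree $4$ or $6$. These last results also let the torus vary, which we do not. To our knowledge, the problem was open for a general fixed torus, even a maximal one in $\PGL_d$.

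\subsection{Main theorem and its refinements}

\begin{thm}\label{main}
Let $(G,H,H^\circ)$ be an adelic triple and $\{g_n\}$ any sequence in $G(\A)$. One of the following holds.
\begin{enumerate}
\item Every compact subset of $X_G$ meets only finitely many of the sets $g_nH^\circ G(\Q)/G(\Q)$.
\item There are $\delta\in G(\A)$, $\gamma\in G(\Q)$ and a connected observable subgroup $L\supset\gamma H\gamma^{-1}$ such that, along a subsequence,
\[
[(g_n)_*\mu_{H^\circ}]\to[\delta_*\mu_J],\qquad J=L(\A)^+\cdot\gamma H^\circ\gamma^{-1}.
\]
\end{enumerate}
\end{thm}

If (1) fails, then along a subsequence $g_n\in\delta_n\gamma_nH^\circ$ with $\delta_n\to\delta$ and $\gamma_n\in G(\Q)$. Choose a connected observable $L$ of least dimension containing infinitely many $\gamma_nH\gamma_n^{-1}$. Theorem \ref{main} then follows from the next statement.

\begin{thm}\label{rational}
Let $(G,H,H^\circ)$ be an adelic triple and $\gamma_n\in G(\Q)$. Let $L$ be a connected observable subgroup containing all $\gamma_nH\gamma_n^{-1}$, and suppose that no proper observable subgroup of $L$ contains infinitely many of them. Then every subsequence has a further subsequence along which $J=L(\A)^+\gamma_nH^\circ\gamma_n^{-1}$ is constant and $[(\gamma_n)_*\mu_{H^\circ}]\to[\mu_J]$.
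\end{thm}

As in \cite{SZ1,Zha}, the normalizing constants are volumes of polytopes. The next theorem replaces both the non-divergence and the linearization arguments of the real case.

\begin{thm}\label{nondiv}
Let $V$ be a representation of a connected group $H$, and let $\cC\subset H(\A)$ be compact. There are $C,\alpha>0$ such that for every adelic norm $\cN$ on $V$ and every $R>0$, the set
\[
\{h\in\cC \mid \cN\circ h\text{ has an $R$-isolated subspace that is not $H$-invariant}\}
\]
has Haar measure at most $Ce^{-\alpha R}$. The constants depend on $V$ only through its dimension and its weights on a maximal torus, and $\alpha$ does not depend on $\cC$.
\end{thm}

\subsection{Examples and Applications}

Let $\K$ be a number field and $\Lambda\subset\K$ a full lattice, with order $\mathcal O(\Lambda)=\{x\mid x\Lambda\subset\Lambda\}$. The \emph{packet} of $\Lambda$ consists of the homothety classes of the lattices $t\Lambda'\subset\K\otimes\R$, where $t\in(\K\otimes\R)^\times$ and $\Lambda'$ is the image of $\Lambda$ under a finite idele of $\K$. It carries the image $\mu_\Lambda$ of the Haar probability measure of $\A_\K^\times/\A^\times\K^\times$.

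\begin{coro}\label{packets}
Fix any number field $\K$. The family $\{\mu_\Lambda\}$ is tight. If $[\mathcal O_{\K'}:\mathcal O(\Lambda_n)\cap\K']\to\infty$ for every subfield $\K'\neq\Q$, then $\mu_{\Lambda_n}$ converges to the Haar probability measure on the space of lattices.
\end{coro}

The escape of mass mentioned in \cite{SZ2} concerns single closed geodesics, not whole packets. Section \ref{secEx} also compares Theorem \ref{main} with the real theorem.

\subsection{Organization of the paper}

Section \ref{secND} proves Theorem \ref{nondiv}. At one prime we use the marking method of Kleinbock--Margulis \cite{KM}, with Harder--Narasimhan polygons as in de Saxc\'e \cite{dS}. The new part is an induction in which the primes and the representation both grow.

Section \ref{secRig} proves a rigidity theorem for adelic tori. Obtaining entropy from disjoint Hecke translates goes back to Bourgain--Lindenstrauss \cite{BL}. Obtaining invariance by conditioning that argument on leafwise measures is an idea of Einsiedler--Lindenstrauss \cite{EL2}, who treat forms of $\SL_2^k$.

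Section \ref{secEq} proves Theorem \ref{rational}. The polytopes and the use of observability there follow \cite{SZ1,Zha}.

\section{Representation and non-divergence}\label{secND}

\subsection{One prime}

Let $d=\dim V$, and let $m_1\le\dots\le m_d$ be the logarithms of the successive minima of an adelic norm. We use three standard facts. The first two hold because a reduced basis is orthogonal up to a factor $e^{O(d^2)}$.

\begin{itemize}
\item[(G1)] The least height of a $k$-dimensional subspace and the least height of a line in $\bigwedge^kV$ are both $m_1+\dots+m_k+O(d^3)$. The least height of a line in $V\otimes V$ is $2m_1+O(d^3)$.
\item[(G2)] If $m_{k+1}-m_k\ge R>0$, the lines of height at most $m_k$ span an $(R-O(d^3))$-isolated subspace of height $m_1+\dots+m_k+O(d^3)$. Conversely, an $R$-isolated subspace of dimension $k$ forces $m_{k+1}-m_k\ge R-O(d^3)$.
\item[(G3)] $\hgt(E+E')+\hgt(E\cap E')\le\hgt(E)+\hgt(E')$. This is a sum of local inequalities. It improves by $\log p$ for each $p$ at which the unit balls of $E$ and $E'$ do not generate that of $E+E'$.
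\end{itemize}

The \emph{Gauss norm} of a vector-valued polynomial on a ball $u_0+p^i\Z_p^r$ is the largest norm of a coefficient in the variable $(u-u_0)/p^i$.

\begin{lem}\label{oneprime}
There is an absolute $C_0$ with the following property. Let $\phi:\Z_p^r\to\End(V\otimes\Q_p)$ be a polynomial of degree at most $b$, where $b\geq1$, with $\det\phi\not\equiv0$. Let $R\ge C_0d^3b\log p$. For all $u$ outside a set of measure $d^2b/p$, and every $R$-isolated subspace $E$ of $\cN\circ\phi(u)$, the norm $\|\phi(u)w\|_p$ equals the Gauss norm of $\phi(\cdot)w$ on $\Z_p^r$. Here $w$ spans $\bigwedge^{\dim E}E$.
\end{lem}

\begin{proof}
Write $\hgt_u$ for the height of $\cN\circ\phi(u)$. For a ball $B$, define $\hgt_B$ by using the Gauss norm on $B$ at the place $p$. It satisfies the inequality (G3), since the Gauss norm is a lattice norm over the valued field $\Q_p(u)$. Put $B_i=u+p^i\Z_p^r$ and $\beta=db\log p$. Then $\hgt_{B_i}$ decreases to $\hgt_u$ in steps of at most $\beta$.

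Let $\pi$ be the largest convex function on $[0,d]$ with $\pi(\dim E)\le\hgt_{B_0}(E)$ for all $E$. By (G3), the subspaces at its vertices form a flag. Start with this flag. At stage $i=1,2,\dots$, keep adding subspaces $E$ that are comparable with every current member and satisfy $\hgt_{B_i}(E)<\pi(\dim E)$, until none is left. Do so by a rule depending only on $B_i$. An added $E$ was not eligible at stage $i-1$, so $\hgt_{B_i}(E)\ge\pi(\dim E)-\beta$.

Suppose $E$ enters at stage $i\ge0$. The normalized polynomial $\phi(\cdot)w$ on $B_i$ has non-zero reduction modulo $p$, of degree at most $db$. With conditional probability at least $1-db/p$ this reduction does not vanish at $B_{i+1}$, and then $\hgt_u(E)=\hgt_{B_i}(E)$. At most $d$ non-zero subspaces ever enter. So outside a set of measure $d^2b/p$ this equality holds for all of them.

Fix such a $u$, with final flag $(E_j)$. We have $\hgt_u(E_j)\le\pi(\dim E_j)$, and $\hgt_u(E')\ge\pi(\dim E')-\beta$ for every $E'$ comparable with the whole flag. For any $E$, (G3) gives
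\[
\hgt_u(E)\ge\sum_j\big(\hgt_u(E\cap E_j+E_{j-1})-\hgt_u(E_{j-1})\big)\ge\pi(\dim E)-d\beta,
\]
where the last step uses convexity of $\pi$. The convex function $k\mapsto m_1+\dots+m_k$ of $\cN\circ\phi(u)$ is at most $\pi+O(d^3)$ at the vertices of $\pi$. Hence it equals $\pi+O(d^3+d\beta)$ everywhere.

If $E$ is $R$-isolated, (G2) now shows that $\dim E$ is a vertex of $\pi$. The member $E_*$ of the initial flag of that dimension has $\hgt_u(E_*)\le\hgt_u(E)+d\beta$. So $E=E_*$, which entered at stage $0$.
\end{proof}

\subsection{Case of tori}

Fix a torus $T$ of dimension $r$. Constants in this subsection may depend on $T$. A prime is \emph{split} if it splits completely in the splitting field of $T$. For each split $p$, fix an embedding of that field in $\Q_p$. A cocharacter $\lambda$ of $T_{\overline\Q}$ then gives a $\Q_p$-cocharacter $\lambda_p$, and $T(\Z_p)=(\Z_p^\times)^r$.

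For any connected group $H$, let $\fa_H$ be the real dual of its group of $\Q$-characters. Define $\ell:H(\A)\to\fa_H$ by $\langle\chi,\ell(h)\rangle=\log|\chi(h)|_\A$. The set $Y_s=\{t\in X_T\mid\|\ell(t)\|\le s\}$ is compact and has Haar measure $m(Y_s)\ll s^r$ for $s\ge1$.

A representation has \emph{size at most $z$}, where $z\ge2$, if its dimension and the norms of its weights are at most $z$. Put
\[
\beta(V,\cN,R)=m\{t\in Y_1\mid\cN\circ t\text{ has a non-invariant $R$-isolated subspace}\}.
\]
A norm on a representation $W$ is \emph{adapted} at a split prime $p$ if $\|w\|_p=\max_\chi\|w_\chi\|_p$ for all $w$, where the $w_\chi$ are the weight components. In that case $w$ is \emph{pure} at $p$ if only one $\chi$ attains the maximum.

Let $P$ be large. By Chebotarev's theorem, some interval of length $P^{3/4}$ in $[P,2P]$ contains a set $S$ of $\lceil P^{1/2}\rceil$ split primes and one further split prime $p_0$. Suppose $W$ has size at most $z$ and its norm is adapted at $S\cup\{p_0\}$. Choose $\lambda$ of norm $z^{O(1)}$ that separates the weights of $W$, and set
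\[
\tau_p=\lambda_p(p)\,\lambda_{p_0}(p_0)^{-1}\in T(\Q_p)\times T(\Q_{p_0}),\qquad p\in S.
\]
A \emph{string} is a family $(\tau_p^jt)_{0\le j<J}$ with $J\le P^{1/4}$. Strings have three properties.

\begin{itemize}
\item[(S1)] Along a string only the norms at $p$ and $p_0$ change, and heights vary by at most $z^{O(1)}J\log P$.
\item[(S2)] A fixed vector is impure at $p$ for fewer than $\dim W$ values of $j$. Indeed, its logarithmic norm is a maximum of affine functions of $j$ with distinct slopes.
\item[(S3)] If $Z\subset Y_1$ contains at most $A$ terms of each string, for given $p$ and $J$, then $m(Z)\le z^{O(1)}A/J$. Indeed, the sets $\tau_p^{-j}Z$ lie in $Y_{z^{O(1)}}$, because $|\log(p/p_0)|\le P^{-1/4}$, and they cover no point more than $A$ times.
\end{itemize}

Given $(V,\cN)$ and $W=\bigwedge^kV$, define $\cN^*$ on $W$ by replacing the induced norm by $\max_\chi\|w_\chi\|_p$ at each $p\in S\cup\{p_0\}$. It is adapted at these primes, and $(\cN\circ t)^*=\cN^*\circ t$.

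\begin{lem}\label{adapt}
Suppose $V$ has size at most $z$ and $R\ge C_1z^4\log P$, with $C_1$ large. For $t\in Y_1$ outside a set of measure $z^{O(1)}P^{-1/2}$, the top exterior power of every $R$-isolated subspace of $\cN\circ t$ is an $R$-isolated line for $\cN^*\circ t$.
\end{lem}

\begin{proof}
On $T(\Z_p)$, the representation multiplied by a monomial is a polynomial of degree $O(z)$. The associated Gauss norm is the new norm at $p$. Apply Lemma \ref{oneprime} on each coset of $T(\Z_p)$, for each $p\in S\cup\{p_0\}$. Outside the stated set, passing to $\cN^*$ does not change the height of our line. It does not decrease any other height.
\end{proof}

Call $\bigoplus_\chi W_\chi\otimes W_\chi$ the \emph{diagonal part} of $W\otimes W\otimes\Q_p$, and $\bigoplus_{\chi\ne\psi}W_\chi\otimes W_\psi$ the \emph{off-diagonal part}. For a norm $\cN$ on $W$ adapted at $S$, define $\cN'$ on $W\otimes W$ by multiplying the tensor norm by $p$ on the off-diagonal part, at each $p\in S$. Again $(\cN\circ t)'=\cN'\circ t$.

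\begin{lem}\label{square}
Let $w\in W$ be a rational vector that is not an eigenvector of $T$. Put $n=\dim W\otimes W$, $\eta=1/(100n)$ and $\Lambda=\sum_{p\in S}\log p$.
\begin{enumerate}
\item An invariant subspace containing $w\otimes w$ contains, over each $\Q_p$ with $p\in S$, a non-zero off-diagonal vector.
\item Suppose $\Lambda/n^5$ is large, the height of $\Q w$ is within $\eta\Lambda$ of the least height of a line, and $w$ is impure at no more than $\eta|S|$ primes of $S$. Then $\cN'$ has a non-invariant $\Lambda/(4n^2)$-isolated subspace.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Order the weights by $\lambda$, and let $\chi,\psi$ be the two highest that occur in $w$. The component of $w\otimes w$ of weight $\chi+\psi$ is $w_\chi\otimes w_\psi+w_\psi\otimes w_\chi$.

(2) Scale the real norm so that the least height of a line for the tensor norm is $0$. Passing to $\cN'$ changes the norm of $w\otimes w$ only at impure primes. So its $\cN'$-height is at most $4\eta\Lambda+O(n^3)\le\Lambda/(20n)$. By (1) and (G1), an invariant subspace containing $w\otimes w$ has $\cN'$-height at least $\Lambda-O(n^3)$. This applies to the whole space, so the last minimum $m_n$ of $\cN'$ exceeds $\Lambda/(2n)$.

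The interval $[\Lambda/(20n),\Lambda/(2n)]$ contains an interval of length $\Lambda/(3n^2)$ free of the $m_i$. The subspace that (G2) attaches to this gap contains $w\otimes w$ and has height at most $\Lambda/2+O(n^3)$. It is therefore not invariant.
\end{proof}

We first prove a weak bound for all representations at once.

\begin{prop}\label{weak}
There is a constant $A_0$ such that $\beta(V,\cN,R)\le2R^{-1/5}$ whenever $V$ has size at most $z$ and $R\ge4^{A_0z}$.
\end{prop}

\begin{proof}
Take $\log P=R^{1/2}$ and $J=\lfloor R^{1/4}\rfloor$. For $A_0$ large, each factor $4^{O(z)}$ below is at most $R^{1/100}$. Fix $k$ and let $W=\bigwedge^kV$. Then $V_k=W\otimes W$ has size at most $4^z$.

Let $Z_p$ be the set of $t\in Y_1$ for which $\cN^*\circ t$ has an $R$-isolated line that is impure at $p$. By (S1), the terms of a string that have an $R$-isolated line all have the same one. So (S2) and (S3) give $m(Z_p)\le4^{O(z)}/J$. By Markov's inequality, outside a set of measure $4^{O(z)}/J$ an $R$-isolated line is impure at no more than $\eta|S|$ primes. Such a line has least height. Lemmas \ref{adapt} and \ref{square} now give
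\begin{equation}\label{rec}
\beta(V,\cN,R)\le R^{-1/5}+\sum_{k<\dim V}\beta\big(V_k,(\cN^*)',\exp(R^{1/3})\big).
\end{equation}

Put $z_0=z$, $R_0=R$, $z_{j+1}=4^{z_j}$ and $R_{j+1}=\exp(R_j^{1/3})$. The condition $R_j\ge4^{A_0z_j}$ persists, so \eqref{rec} can be iterated. The accumulated error is $\sum_jz_0\cdots z_{j-1}R_j^{-1/5}\le2R^{-1/5}$. It remains to show that the terms $\beta$ vanish after finitely many steps.

Fix a rational basis $(\xi_i)$ of $\Lie T$, and put $D(\cN)=\sum_v\log^+\max_i\|\xi_i\|_v$, using operator norms. This is finite and is unchanged by $\cN\mapsto\cN\circ t$. If $w$ represents a non-invariant subspace, then some $\xi_iw$ is not proportional to $w$. So that subspace can be $R$-isolated only if $R\le D(\cN)+\log z$.

Next, $D((\cN^*)')\le D(\cN)+\log2z$. Indeed, at a modified prime the new norm is adapted, so the operator norm of $\xi_i$ is its spectral radius. At the other primes one uses the ultrametric inequality. Hence a non-zero term at step $j$ requires $R_j\le D(\cN)+\sum_{i\le j}\log2z_i$. This fails for large $j$.
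\end{proof}

\begin{prop}\label{strong}
For each $z$ there are $C,\alpha>0$ such that $\beta(V,\cN,R)\le Ce^{-\alpha R}$ for all $V$ of size at most $z$, all $\cN$ and all $R$.
\end{prop}

\begin{proof}
Constants may now depend on $z$, and $R$ is large. Take $P=e^{cR}$ with $c>0$ small. Fix $W=\bigwedge^kV$ with the norm $\cN^*$, and put $n=\dim W\otimes W$. Let $\lambda$ separate the weights of $W$ and of every $\bigwedge^i(W\otimes W)$. By Lemma \ref{adapt}, it suffices to bound the measure of the set of $t\in Y_1$ having a non-invariant $R$-isolated line $\Q w_t\subset W$. Set $\theta_1=P^{-c'}$ and $\theta_{i+1}=\theta_i^2/8$, with $c'>0$ so small that $\theta_{n+1}\ge P^{-1/16}$.

\emph{Few pure primes.} Let $Z$ be the set of these $t$ for which $w_t$ is pure at fewer than $\theta_1|S|$ primes of $S$. For $t\in Z$ and $p\in S$, (S2) gives $0\le j\le\dim W$ such that $w_t$ is pure at $p$ for $t'=\tau_p^jt$. Since $c$ is small, $\Q w_t$ is still the unique line of least height at $t'$. It has at most $\theta_1|S|+1$ pure primes there, and $p$ is one of them. So a given $t'$ arises from $O(\theta_1|S|)$ pairs $(p,j)$. All $t'$ lie in $Y_{O(1)}$. Hence $|S|\,m(Z)\ll\theta_1|S|$.

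\emph{Many pure primes.} Consider the remaining $t$. For $E\subset W\otimes W$ put
\[
e_t(E)=\hgt_t(E)-2\dim E\cdot\hgt_t(\Q w_t),
\]
so that $e_t(E)\ge-O(1)$ by (G1). Call $E$ \emph{diagonal at $p$} if the reduction modulo $p$ of its unit ball lies in the diagonal part. Let $J=\lfloor P^{1/8}\rfloor$ and $\Delta=C_2J\log P$, with $C_2$ large.

A \emph{sheet} at $t$ is a subspace $E\ni w_t\otimes w_t$, of dimension $i$ say, that is diagonal at $\theta_i|S|$ or more primes of $S$ and has $e_t(E)\le3^i\Delta$. The line through $w_t\otimes w_t$ is a sheet. Choose a sheet $E_t$ of maximal dimension, measurably and $T(\Q)$-equivariantly. By Lemma \ref{square}(1), $E_t$ is not invariant.

Let $t,t'$ lie in one string of length $J$ for a prime $q\in S$, and suppose that $E_t\ne E_{t'}$ both have dimension $i$. We claim that they have fewer than $\theta_i^2|S|/4$ diagonal primes in common. By (S1) and (G3), $E=E_t+E_{t'}$ has $e_t(E)\le3^{i+1}\Delta$. A common diagonal prime $p\ne q$ at which $E$ is not diagonal improves this bound by $\log p$. As $e_t(E)\ge-O(1)$, there are only $O(J)$ such primes. If the claim failed, $E$ would thus be a larger sheet at $t$.

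By inclusion--exclusion, $S$ cannot contain $\lceil2/\theta_i\rceil$ subsets of density at least $\theta_i$ whose pairwise intersections have density below $\theta_i^2/4$. So a string carries $O(P^{1/16})$ distinct subspaces $E_t$. By (S2) and (S3), the set of $t$ for which the top exterior power of $E_t$ is impure at $q$ has measure $O(P^{-1/16})$.

Apply Markov's inequality, and note that $\Delta=o(\Lambda)$. Outside a set of measure $O(P^{-1/16})$, Lemma \ref{square}(2) applies to the line $\bigwedge^iE_t$ in $\bigwedge^i(W\otimes W)$. The remaining $t$ are therefore counted by $n$ quantities $\beta(\,\cdot\,,\,\cdot\,,R')$, with $R'\gg P^{1/2}$ and representations of bounded size. By Proposition \ref{weak} these are $O(P^{-1/10})$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{nondiv}]
For a torus, cover the image of $\cC$ by finitely many translates of $Y_1$ and use Proposition \ref{strong}.

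For $H=\mathbb G_a$, take a prime $p\asymp e^{cR}$ with $c$ small. Apply Lemma \ref{oneprime} to the orbits of $p^{-j}\Z_p$ in $\A/\Q$. The sets where its conclusion fails increase with $j$ and have measure $O(1/p)$. Their union contains every point with a non-invariant $R$-isolated subspace, since for such a subspace the Gauss norm tends to infinity with $j$.

A connected $H$ is generated by finitely many $\Q$-subgroups $H_i$, each a torus or a copy of $\mathbb G_a$. Let $B_i$ be the set of $h\in H(\A)$ for which $\cN\circ h$ has an $R$-isolated subspace that is not $H_i$-invariant. Fix a compact neighborhood $\cC_i$ of the identity in $H_i(\A)$. For each $h$, the cases above applied to $\cN\circ h$ show that $\{t\in\cC_i\mid ht\in B_i\}$ has measure $O(e^{-\alpha R})$. Integrate over $h\in\cC\cC_i^{-1}$ with a right Haar measure. This shows that $B_i\cap\cC$ has measure $O(e^{-\alpha R})$. Now sum over $i$.
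\end{proof}

\section{Diffuse measures and rigidity}\label{secRig}

In this section $G$ is connected and of simply connected type, $N=N_G$ and $\fg=\Lie G$. The letter $F$ denotes a connected normal $\Q$-subgroup of $G$ contained in $N$. Both $F$ and $G/F$ are of simply connected type.

\begin{defi}
A finite measure on $X_G$ is \textbf{diffuse} if it is the image of a countable sum $\sum\sigma_j$ of compactly supported measures on $G(\A)$ with the following property. For each place $v$ and each finite-dimensional $\cF\subset\Q[G]$ there are $\alpha>0$ and constants $C_j$ such that
\[
\sigma_j\{g\mid|f(g_v)|_v<\ep\|f\|\}\le C_j\ep^\alpha\qquad\text{for all }f\in\cF\otimes\Q_v,\ \ep>0.
\]
\end{defi}

This property passes to smaller measures and to images in $X_{G/F}$. It implies that, for a proper subvariety $Z$ of $G_{\Q_v}$, the image of $\{g\mid g_v\in Z\}$ is a null set.

\subsection{Unipotent invariance}

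\begin{lem}\label{lift}
Let $\mu$ be a finite $F(\A)$-invariant measure on $X_G$. Then $\mu$ is determined by its image in $X_{G/F}$. In particular, if that image is $(N/F)(\A)$-invariant, then $\mu$ is $N(\A)$-invariant.
\end{lem}

\begin{proof}
By the Hasse principle \cite[Chapter 6]{PR}, an $F$-torsor with an adelic point has a rational point. So each non-empty fibre of $X_G\to X_{G/F}$ is a single $F(\A)$-orbit, and it carries a unique invariant probability measure.
\end{proof}

We use the theorem of Ratner and Margulis--Tomanov in the form of \cite[Theorem 2]{Tom}. Let $\Gamma$ be an $S$-arithmetic lattice in $N(\Q_S)$, and let $U$ be generated by one-parameter unipotent subgroups. Then every $U$-invariant ergodic probability measure on $N(\Q_S)/\Gamma$ is the Haar measure of a closed orbit $gM'\Gamma/\Gamma$, where $M'$ has finite index in $M(\Q_S)$ for a $\Q$-subgroup $M$, and $g^{-1}Ug\subset M'$.

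\begin{lem}\label{ratner}
Let $U\le G(\Q_v)$ be generated by one-parameter unipotent subgroups, and let $\mu$ be a finite $U$-invariant measure on $X_G$. Suppose that for almost every $gG(\Q)$, each $\Q$-subgroup containing $g_v^{-1}Ug_v$ contains $F$. Then $\mu$ is $F(\A)$-invariant.
\end{lem}

\begin{proof}
We may assume that $\mu$ is ergodic. It then lives on one $N(\A)$-orbit, and after a translation on $X_N$. Choose a prime $q$ at which the semisimple part of $F$ splits. Then $F(\Q_q)$ is generated by one-parameter unipotent subgroups and has no proper subgroup of finite index.

Divide $X_N$ by a compact open subgroup away from $S=\{\infty,v,q\}$, and apply the theorem just quoted. By hypothesis $M\supset F$, so the image of $\mu$ is $F(\Q_q)$-invariant. The compact open subgroup is arbitrary, so $\mu$ is $F(\Q_q)$-invariant.

For the lift of $\mu$ to $N(\A)$, left and right invariance under a closed normal unimodular subgroup are equivalent. The lift is thus right invariant under $F(\Q_q)F(\Q)$. This set is dense in $F(\A)$ by strong approximation \cite[Chapter 7]{PR}.
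\end{proof}

\subsection{Invariance under a torus}

Let $T$ be a torus and $T^\circ\le T(\A)$ an open subgroup of finite index $k$. Let $D$ be the group of $t\in T^\circ$ with $\ell(t)=0$ and $t_v=1$ for almost all $v$. Let $c_0:T\to G$ be a homomorphism whose image lies in no proper normal algebraic subgroup of $G$. For each place $v$, let $c_v:T\to G$ be a $\Q_v$-homomorphism with the same weights as $c_0$ in every representation of $G$ over $\overline{\Q}_v$. Then $c_v(T)$ also lies in no proper normal subgroup. Put $c=(c_v):D\to G(\A)$.

\begin{thm}\label{rigid}
A diffuse $c(D)$-invariant measure $\mu$ on $X_G$ is $N(\A)$-invariant.
\end{thm}

For the proof we may assume that $\mu$ is a probability measure and that $G$ is not a torus. Then no $c_v(T)$ is central. Fix $\lambda$ separating the weights of $c_0$ on $\bigwedge\fg$. For a split prime $q$, let $t_q\in D$ equal $\lambda_q(q)^k$ at $q$, be trivial at the other primes, and have real component in the identity component of the maximal $\Q$-split subtorus. That component is $\exp((\log q)\xi)$ for a fixed $\xi$. Put $b_q=c(t_q)$.

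Fix two split primes $p\ne p'$, a lattice $\fg(\Z)$, a compact open subgroup $K_f=\prod K_q$ preserving all $\fg(\Z_q)$, and a compact neighborhood $O$ of the identity in $G(\R)$. Put $Y=\Ad c_p(\lambda_p(p))$ and
\[
\mathcal E_R=\{\ep\in O\times K_f\mid\|[\Ad\ep_p,Y]\|_p\le e^{-R}\}.
\]

\begin{lem}\label{moves}
There is $C$ such that for every large split prime $q$ some $s_q\in c(D)$ has the following properties. It is trivial outside $\{q,\infty\}$, the norms of $\Ad s_q^{\pm1}$ at these two places are at most $q^C$, and $\Ad s_q$ does not preserve $\fg(\Z_q)$.
\end{lem}

\begin{proof}
For large $q$ we have $T(\Z_q)\subset D$, and the weights on $\fg$ remain distinct on the roots of unity in $T(\Z_q)$. If $c_q(T(\Z_q))$ preserves $\fg(\Z_q)$, then this lattice is the sum of its weight spaces, and $s_q=b_q$ works.

Otherwise take the least $i\ge1$ such that the image of $(1+q^i\Z_q)^r$ preserves the lattice. Choose $s_q$ not preserving it in the image of the preceding congruence subgroup, which is $T(\Z_q)$ if $i=1$. Up to a monomial, $\Ad\circ c_q$ is a polynomial of bounded degree, less than $q$. So its Gauss norm is at most $1$ on the smaller ball, and at most $q^C$ on the larger one.
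\end{proof}

For $\kappa>0$, let $\mathcal M_R$ be the set of these $s_q$ with $q\le e^{\kappa R}$ and $q\ne p,p'$. Then $|\mathcal M_R|\ge e^{\kappa R/2}$ for large $R$. Put
\[
\Ret_R=\{x\in X_G\mid s^{-1}s'x\in\mathcal E_Rx\text{ for some }s\ne s'\in\mathcal M_R\}.
\]

\begin{lem}\label{returns}
If $\kappa$ is small, then $\mu(\Ret_R)\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
It suffices to treat each $\sigma_j$, with $\kappa$ independent of $j$. Suppose $g\in\operatorname{supp}\sigma_j$ and $s^{-1}s'g=\ep g\gamma$, where $\ep\in\mathcal E_R$ and $\gamma\in G(\Q)$. The rational matrix $A=\Ad\gamma^{-1}$ has numerators and denominators $\ll_je^{C\kappa R}$. Here and below $C$ is independent of $j$ and $\kappa$. So there are $\ll_je^{C\kappa R}$ possible matrices $A$. We have $A\ne1$, since otherwise $\Ad(s^{-1}s')=\Ad\ep$ would preserve every $\fg(\Z_q)$.

At $p$ we have $\ep_p=g_p\gamma^{-1}g_p^{-1}$. So the function $f_A(x)=[\Ad(x)A\Ad(x)^{-1},Y]$ satisfies $\|f_A(g_p)\|\le e^{-R}$. Its entries lie in a fixed finite-dimensional space. By the choice of $\lambda$, and because the conjugates of $c_p(T)$ generate $G$, the kernel of the linear map $A\mapsto f_A$ is the commutant of $\Ad G$. This is a rational subspace of $\End\fg$.

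Our $A$ is not in the kernel. Otherwise $x\mapsto[\gamma,x]$ would be a homomorphism from $G$ into the center of $N$. Since $G$ is generated by tori, the image would be a central torus of $N$, hence trivial. This would give $A=1$.

The bound on the numerators of $A$ now yields $\|f_A\|_p\gg_je^{-C\kappa R}$. By diffuseness, the $\sigma_j$-measure of all such $g$ is $\ll_je^{C\kappa R}e^{-\alpha(1-C\kappa)R}$. This tends to $0$ if $\kappa$ is small.
\end{proof}

Let $S=\{\infty,p,p'\}$ and $K=\prod_{q\notin S}K_q$. The space $\bar X=K\backslash X_G$ is a finite union of quotients of $G(\Q_S)$ by discrete subgroups. Let $\bar\mu$ be the image of $\mu$. For a large integer $m$, choose $m'$ with $|m\log p-m'\log p'|\le\log p'$, and set $a=b_p^mb_{p'}^{-m'}$. The real component of $a$ is bounded independently of $m$. Write the stable horospherical group of $a$ as $U^-=U_p\times U_{p'}\times U_\infty$.

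We recall the following from \cite[\S\S6--8]{EL1}. For a closed $a$-normalized $U\le U^-$, the leafwise measures $\bar\mu_y^U$ are measures on $U$, defined up to scalars. They satisfy $\bar\mu^U_{uy}u\propto\bar\mu^U_y$ on a conull set. They are equivariant under measure-preserving elements that normalize $U$, and conditioning on an $a$-invariant function does not change them. If almost all of them are left invariant under a subgroup, then so is $\bar\mu$. In addition:

\begin{itemize}
\item[(L1)] If a measure-preserving element centralizes $U'$ and contracts $U''$, then the leafwise measure of $U'\times U''$ is the product of those of the factors.
\item[(L2)] An $a$-ergodic probability measure has a countable generator $\cP_0$ of finite entropy such that $\zeta=\bigvee_{j\ge0}a^{-j}\cP_0$ is subordinate to $U^-$. If $\zeta_U$ is obtained by cutting the atoms of $\zeta$ along $U$-orbits, then $H(\zeta_U\mid a^{-1}\zeta_U)\le-\log|\det\Ad(a)|_{\Lie U}|$.
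\end{itemize}

The leafwise measures of $\mu$ on $X_G$ agree with those of $\bar\mu$. To see this, let $\kappa_y$ be the conditional measure of $\mu$ on the $K$-orbit above $y$. For typical $y$ and $uy$ with $u\in U^-$, the points $a^ny$ and $a^nuy$ approach each other. Infinitely often both lie in one compact set on which $y\mapsto\kappa_y$ is continuous. Since $a$ commutes with $K$, it acts isometrically between fibres, and so $\kappa_{uy}=u\kappa_y$. This gives the assertion.

Let $\cA$ be the $\sigma$-algebra generated by $y\mapsto([\bar\mu_y^{U_p}],[\bar\mu_y^{U_{p'}}])$, so that $a\cA=\cA$. The elements $s_q$ commute with $U_p$ and $U_{p'}$. Hence they preserve each set of $\cA$, viewed in $X_G$, up to a null set. They therefore preserve the conditional measures $\omega_x$ of $\mu$ with respect to $\cA$.

\begin{lem}\label{entropy}
$h_{\bar\mu}(a\mid\cA)\ge\kappa m/32$.
\end{lem}

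\begin{proof}
We use Ma\~n\'e's construction of a partition. Take a compact $Q\subset\bar X$ with $\bar\mu(Q)>1/2$. Take a neighborhood $B$ of the identity in $G(\Q_S)$ that injects at every point of $Q$ and satisfies $BB^{-1}\subset O\times K_p\times K_{p'}$.

Let $Q_i\subset Q$ be the set with first return time $i$. Cut $Q_i$ into $e^{O(i)}$ pieces, so that any two points of a piece differ by an $\ep$ with $a^j\ep a^{-j}\in B$ for $0\le j\le i$. Together with $\bar X\setminus Q$, these pieces form a partition $\cP$. It has finite entropy, since $\sum i\bar\mu(Q_i)\le1$. Put $\cP^n=\bigvee_{|j|\le n}a^{-j}\cP$.

Call $y\in Q$ \emph{good} if its orbit visits $Q$ during both $[-n,-n/2]$ and $[n/2,n]$. The measure of the good points tends to $\bar\mu(Q)$. For good $y$, injectivity at the successive visits shows that each point of $\cP^n(y)$ is $\ep y$, with $a^j\ep a^{-j}\in B$ for all $|j|\le n/2$. The blocks of $\Ad\ep_p$ between different eigenspaces of $Y$ are then $O(p^{-mn/2})$. Put $R=mn/4$ with $n$ large. It follows that any two points of the preimage $\Theta\subset X_G$ of $\cP^n(y)$ differ by an element of $\mathcal E_R$.

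The sets $s(\Theta\setminus\Ret_R)$, $s\in\mathcal M_R$, are therefore disjoint. Hence $\omega_x(\Theta\setminus\Ret_R)\le1/|\mathcal M_R|$. The set of $x$ for which $\Ret_R$ carries more than half of the $\omega_x$-mass of $\cP^n(x)$ has measure at most $2\mu(\Ret_R)$. By Lemma \ref{returns}, for large $n$ we thus have $\omega_x(\cP^n(x))\le2e^{-\kappa R/2}$ on a set of measure at least $1/2$. So $H(\cP^n\mid\cA)\ge\kappa mn/16-1$. Divide by $2n+1$ and let $n\to\infty$.
\end{proof}

\begin{lem}\label{piece}
There are $F\ne1$ and a non-zero $F(\A)$-invariant measure that is at most $\mu$.
\end{lem}

\begin{proof}
\emph{A stabilizer.} For $U=U_p$ or $U_{p'}$, let $I_y=\{u\in U\mid\bar\mu_y^Uu\propto\bar\mu_y^U\}$. Each $u$ lies in a compact group, so the proportionality factor is $1$. Suppose that both groups $I_y$ are trivial almost everywhere.

Apply (L1), first with $b_q^{\pm1}$ for a third split prime $q$ and then with $b_p$. It shows that $\bar\mu_y^{U^-}$ is the product of the three leafwise measures. So two typical points $y$ and $u_pu_{p'}u_\infty y$ in the same atom of $\cA$ have $u_p=u_{p'}=1$. Thus, on almost every ergodic component, $a^{-1}\zeta\vee\cA$ refines $a^{-1}\zeta_{U_\infty}$. By (L2),
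\[
h(a\mid\cA)=H(\cP_0\mid a^{-1}\zeta\vee\cA)\le H(\zeta_{U_\infty}\mid a^{-1}\zeta_{U_\infty})=O(1),
\]
uniformly in $m$. After integration this contradicts Lemma \ref{entropy} for large $m$. Hence $I_y\ne1$ on a set of positive measure, say for $U=U_p$. The case of $p'$ is the same.

\emph{A unipotent group.} We have $I_{ay}=aI_ya^{-1}$. By Poincar\'e recurrence, $I_y$ is a Chabauty limit of groups $a^{-n_i}I_ya^{n_i}$ with $n_i\to\infty$. If $1\ne\exp Z\in I_y$, then $\exp(\Z_pZ)\subset I_y$. Expanding this subgroup shows that $I_y\supset\exp(\Q_pZ')$ for an eigenvector $Z'$ of $\Ad a$. Let $U_y$ be the group generated by all such one-parameter subgroups of $I_y$. Then $U_{ay}=U_y$.

Condition $\mu$ on $U_y=U'$. For $\bar\mu_y^U$-almost every $u$ we have $U'\subset I_{uy}=uI_yu^{-1}$. The measure $\bar\mu_y^U$ is an integral of Haar measures on cosets $uI_y$, so it is left $U'$-invariant. Hence the conditional measure of $\mu$ is $U'$-invariant.

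\emph{Normality.} For $x=gG(\Q)$, let $M(g)$ be the smallest $\Q$-subgroup containing $g_p^{-1}U_xg_p$. It is connected and lies in $N$. Let $w\in\bigwedge\fg$ be a rational vector representing $\Lie M(g)$. Then $\Phi(x)=\sum_v\log\|\Ad(g_v)w\|_v$ is well defined on $X_G$.

For a third split prime $q$ we have $M(b_q^ng)=M(g)$. So, up to $O(1)$, the function $n\mapsto\Phi(b_q^nx)$ is a sum of two convex piecewise linear functions, coming from $q$ and from $\infty$. By recurrence it is bounded along sequences tending to $+\infty$ and to $-\infty$. Both functions are therefore affine. By the choice of $\lambda$, $\Ad(g_q)w$ is an eigenvector of $c_q(T)$. That is, $g_q^{-1}c_q(T)g_q$ normalizes $M(g)$.

For a fixed non-normal $M$, this confines $g_q$ to a proper subvariety. There are countably many $M$, so by diffuseness $M(g)$ is normal almost everywhere. Choose $F\ne1$ such that $M(g)=F$ on a set of positive measure. Restrict each conditional measure to this set and apply Lemma \ref{ratner}.
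\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We use induction on $\dim G$. Let $\mu^F$ denote the least upper bound of the $F(\A)$-invariant measures below $\mu$. It is $F(\A)$-invariant. It is also $c(D)$-invariant, since $F$ is normal.

Suppose $\nu=\mu-\mu^N$ is non-zero. It is diffuse and $c(D)$-invariant, so Lemma \ref{piece} gives $\nu^F\ne0$ for some $F\ne1$. By induction, the image of $\nu^F$ in $X_{G/F}$ is $(N/F)(\A)$-invariant. By Lemma \ref{lift}, $\nu^F$ is $N(\A)$-invariant. This contradicts the maximality of $\mu^N$.
\end{proof}

\section{Translates by $G(\Q)$ and equidistribution}\label{secEq}

We now prove Theorem \ref{rational}, passing to subsequences freely. Let $c_n:H\to L$ be conjugation by $\gamma_n$, and regard $\mu_{H^\circ}$ as a measure on $X_H$. Then $(\gamma_n)_*\mu_{H^\circ}=(c_n)_*\mu_{H^\circ}$. Since $X_L$ is closed in $X_G$, we may work in $X_L$.

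\subsection{A reduction}

Let $M$ be a Levi subgroup of $H$, and consider the variety $\{g\in G\mid gMg^{-1}\subset L\}$. By complete reducibility, its tangent space at $g$ is that of $LgZ_G(M)$. These double cosets are therefore open, and so finite in number. We may thus assume that the maps $c_n|_M$ are conjugate under $L(\overline\Q)$.

Pull back a $z$-extension \cite{Kot} of the reductive quotient of $L$. This gives a central extension $\pi:L'\to L$ by a quasi-trivial torus $Z$, with $L'$ of simply connected type. It is onto on rational and on adelic points, and $\pi(N_{L'}(\A))=L(\A)^+$. Let $H'$, $M'$ and $H'^\circ$ be the preimages of $c_1(H)$, $c_1(M)$ and $c_1(H^\circ)$.

Lift $c_nc_1^{-1}$ to $c_n':H'\to L'$ as follows. On the unipotent radical use the unique lift. On $M'$ use conjugation by a lift of the conjugating element. The latter map is defined over $\Q$: a Galois conjugate differs from it by a homomorphism from the connected group $M'$ to the finite group $Z\cap N_{L'}$.

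We have $c_n'(H')=\pi^{-1}(c_nH)$, and a subgroup of $L$ is observable exactly when its preimage is. Every function in $C_c(X_L)$ is the integral over $X_Z$ of a function in $C_c(X_{L'})$. So the theorem for the $c_n'$ implies the theorem for the $c_n$. After renaming, we are in the following situation.

\begin{itemize}
\item The group $G$ is of simply connected type. Put $N=N_G$.
\item The maps $c_n:H\to G$ are embeddings with observable images, and their restrictions to $M$ are conjugate under $G(\overline\Q)$.
\item No proper observable subgroup of $G$ contains infinitely many $c_n(H)$.
\end{itemize}

In each representation of $G$, the weights of $c_n$ are independent of $n$. So Theorem \ref{nondiv} applies uniformly in $n$. The induced map $\bar c:H\to G/N$ is also independent of $n$. It is onto, because normal subgroups are observable. In particular $J=N(\A)c_n(H^\circ)$ is independent of $n$.

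Let $\fk$ be the kernel of $\fa_H\to\fa_G$, and let $\fs\cong\fa_G$ be a complement. The split central torus of $M$ gives a homomorphic section $t\mapsto h_t\in H(\R)$ of $\ell$, with values in $H^\circ$. We have $\bar c(h_t)=1$ for $t\in\fk$. The fibres of $\ell$ on $X_H$ have finite volume \cite[Chapter 5]{PR}. We normalize $\mu_{H^\circ}$ so that it projects to Lebesgue measure on $\fk\oplus\fs$.

The image of $H^\circ\cap\ker\ell$ in the group $X_{G/N}$ carries an invariant probability measure, so it is compact. Hence the image of $H^\circ$ is a closed subgroup, an extension of $\fs$ by a compact group. Its preimage in $X_G$ is the orbit of $J$. We take $\mu_J$ to be the $N(\A)$-invariant lift of its Haar measure, normalized to project to Lebesgue measure on $\fs$.

\subsection{Polytopes and cones}

\begin{lem}\label{lines}
Suppose that finitely many rational lines in representations of $G$ are all preserved by $c_n(H)$, with characters $\chi_i$ of $H$, for infinitely many $n$. If $\sum k_i\chi_i$ vanishes on $\fk$ for some positive integers $k_i$, then each line is $G$-invariant. In particular each $\chi_i$ vanishes on $\fk$.
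\end{lem}

\begin{proof}
After scaling the $k_i$, the character $\sum k_i\chi_i$ comes from $G$. Take the corresponding tensor product of the lines, and twist by the inverse of that character. We obtain a vector fixed by infinitely many $c_n(H)$. Its stabilizer is observable, so it equals $G$. A group that preserves the line of a pure tensor preserves the line of each factor.
\end{proof}

Give each representation $V$ of $G$ the standard adelic norm $\cN$ of some basis, so that all heights are non-negative. For a character $\chi$ of $H$, let $A_n(V,\chi)$ be the least height of a non-zero $c_n(H)$-invariant rational subspace on which $H$ has determinant $\chi$. Set it equal to $\infty$ if there is none. Only finitely many $\chi$ occur for a given $V$. For such a subspace $E$,
\begin{equation}\label{ht}
\hgt_{\cN\circ c_n(h)}(E)=\hgt_\cN(E)+\langle\chi,\ell(h)\rangle.
\end{equation}

Fix an embedding $G\subset\SL(V_0)$ with observable image \cite[\S2]{Zha}, and define
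\[
\Omega_n(r)=\{t\in\fk\mid\langle\chi,t\rangle+A_n(V_0,\chi)\ge-r\text{ for all }\chi\},\qquad\Omega_n=\Omega_n(0).
\]
If $\fk=0$, this is a point, to which we give volume $1$.

\begin{lem}\label{poly}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item Let $\cC\subset H(\A)$ be compact. The images of Haar measure on $\cC$ under $h\mapsto c_n(h_th)G(\Q)$, for all $n$ and all $t\in\Omega_n$, form a tight family.
\item Each $\Omega_n$ is bounded, and $\Omega_n$ contains a ball of $\fk$ whose radius tends to infinity.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\cN\circ c_n(h_th)$, invariant subspaces of $V_0$ have height at least $-O(1)$ by \eqref{ht}, and $V_0$ has height $0$. Suppose $m_1\le-R$ with $R$ large, and let $d=\dim V_0$. The interval $[-R,-R/2]$ contains a gap of length $R/(2d)$ between the $m_i$. By (G2) there is an $(R/(2d)-O(1))$-isolated subspace of height at most $-R/2+O(1)$. It cannot be invariant. Now apply Theorem \ref{nondiv} and Mahler's criterion.

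(2) Boundedness follows from (1), since $c_n:X_H\to X_G$ is proper. There are finitely many subspaces of bounded height. So we may assume that each $A_n(V_0,\chi)$ either tends to infinity or is attained by a subspace independent of $n$. Consider the characters of the second kind that are non-zero on $\fk$. By Lemma \ref{lines}, no non-trivial non-negative rational combination of them vanishes on $\fk$. By Gordan's theorem, they are all positive on a non-empty open cone in $\fk$. Each ball in this cone lies in $\Omega_n$ for large $n$.
\end{proof}

Fix $r$. By (2) and convexity, each of the following has volume $o(\Vol\Omega_n)$: the set $\Omega_n(r)\setminus\Omega_n$, the $r$-neighborhood of $\partial\Omega_n$, and the part of $\Omega_n$ within distance $r$ of any hyperplane.

Fix non-negative $\varphi\in C_c(\fk)$ and $\psi\in C_c(\fs)$ with $\int\varphi=1$. Put
\[
\sigma=\big((\varphi\otimes\psi)\circ\ell\big)\mu_{H^\circ},\qquad
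\nu_n=\frac1{\Vol\Omega_n}\int_{\Omega_n}(h_t)_*\sigma\,dt.
\]
Write $\sigma=\sum\sigma^{(j)}$, where each $\sigma^{(j)}$ is the image of a measure with bounded density on a compact subset of $H(\A)$. Decompose $\nu_n=\sum\nu_n^{(j)}$ accordingly. By Lemma \ref{poly}, we may assume that each $(c_n)_*\nu_n^{(j)}$ converges, without loss of mass, to a measure $\mu^{(j)}$. Then $(c_n)_*\nu_n\to\mu=\sum\mu^{(j)}$.

\subsection{Step I}

\begin{prop}\label{diffuse}
The measure $\mu$ is diffuse.
\end{prop}

\begin{proof}
Fix $v$ and $\cF$. We may assume that $\cF$ is invariant under left translation. Let $V=\cF^*$, of dimension $d$, and let $\xi\in V$ be evaluation at the identity. Then $f(g)=\langle f,g\xi\rangle$, and $G\xi$ spans $V$. Let $\cC\subset G(\A)$ be open and relatively compact, and let $\|f\|=1$. We will show that the image $\mathcal U$ of $\{g\in\cC\mid|f(g_v)|<\ep\}$ satisfies
\[
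\mu^{(j)}(\mathcal U)\ll_{j,\cC}\ep^\alpha,
\]
with $\alpha$ independent of $j$ and $\cC$. This suffices: lift each $\mu^{(j)}$ to a fundamental domain and cut it into relatively compact pieces. We take $\ep$ small, and a power of $v$ if $v$ is finite.

Define $\cN_\ep\ge\cN$ by replacing the norm at $v$ with $\max(\|x\|,\ep^{-1}|\langle f,x\rangle|)$, or with its Euclidean analogue if $v=\infty$. Suppose that $c_n(h_th)\gamma=g\in\cC$ and $|f(g_v)|<\ep$. Here $\gamma\in G(\Q)$, $t\in\Omega_n$, and $h$ lies in the compact set attached to $j$.

For $\cN_\ep\circ g$, the line $\Q\xi$ has height $O(1)$, while $V$ has height $\log(1/\ep)+O(1)$. By (G2) there is an $R$-isolated subspace $E\ni\xi$ with $R=\log(1/\ep)/(2d^2)$. It is proper, so it is not $G$-invariant. The subspace $E'=\gamma E$ is $R$-isolated for $\cN_\ep\circ c_n(h_th)$. By Theorem \ref{nondiv}, for each $t$ it is $c_n(H)$-invariant unless $h$ lies in a set of measure $O(\ep^\alpha)$.

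Suppose $E'$ is invariant, with determinant $\chi$. For $\cN\circ c_n(h_th)$, the height of $E'$ is at most $O_\ep(1)$, and every subspace has height at least $-O(1)$. By \eqref{ht},
\[
-O(1)\le A_n(V,\chi)+\langle\chi,t\rangle\le\hgt_\cN(E')+\langle\chi,t\rangle\le O_\ep(1).
\]
If $\chi$ is non-zero on $\fk$, this confines $t$ to a bounded neighborhood of a hyperplane. Such $t$ form a proportion of $\Omega_n$ that tends to $0$. If $\chi$ vanishes on $\fk$, then $E'$ belongs to a finite set independent of $n$. For large $n$, Lemma \ref{lines} makes $E'$ invariant under $G$, which is a contradiction.

Thus $\limsup_n(c_n)_*\nu_n^{(j)}(\mathcal U)\ll\ep^\alpha$. As $\mathcal U$ is open, the bound passes to $\mu^{(j)}$.
\end{proof}

\subsection{Step II}

\begin{prop}\label{invariant}
The measure $\mu$ is $N(\A)$-invariant.
\end{prop}

\begin{proof}
Each $\nu_n$ is invariant under $H^\circ\cap\ker\ell$. Also $\|h_*\nu_n-\nu_n\|\to0$ as $h\to1$, uniformly in $n$. Apart from this we use only three facts: $\mu$ is diffuse, the $c_n|_M$ are conjugate, and no proper normal $\Q$-subgroup contains infinitely many $c_n(H)$. These facts pass to $G/F$, so we may use induction on $\dim G$. There are three cases.

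\emph{Case 1: $c_n(N_H)\ne1$ for infinitely many $n$.} For a suitable prime $v$, the group $N_H$ is generated over $\Q_v$ by finitely many one-parameter unipotent subgroups. Their $\Q_v$-points are divisible, so they lie in $H^\circ\cap\ker\ell$. Thus $(c_n)_*\nu_n$ is invariant under $\exp(\Q_vZ_n)$ for a nilpotent $Z_n$ of norm $1$. In the limit, $\mu$ is invariant under a non-trivial one-parameter unipotent group $U$.

\emph{Case 2: the differentials $dc_n$ are unbounded at some place $v$.} We argue as in \cite{EMS}. Choose $\xi_n\to0$ in $\Lie H\otimes\Q_v$ with $dc_n(\xi_n)\to Z\ne0$. The weights are fixed, so $Z$ is nilpotent. For $s\in\Q_v$ we have $\exp(s\xi_n)\to1$ and $c_n(\exp s\xi_n)\to\exp(sZ)$. So $\mu$ is invariant under $U=\exp(\Q_vZ)$.

In both cases, let $F$ be the smallest normal $\Q$-subgroup containing $U$. If a $\Q$-subgroup does not contain $F$, then it contains $g_v^{-1}Ug_v$ only for $g_v$ in a proper subvariety. By diffuseness and Lemma \ref{ratner}, $\mu$ is $F(\A)$-invariant. Induction and Lemma \ref{lift} finish these two cases.

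\emph{Case 3: neither holds.} Let $T$ be the central torus of $M$. Then $c_n(H)=c_n(T)$ for large $n$. The normal closure of $c_1(T)$ is defined over $\Q$ and contains every $c_n(T)$, so it is $G$. By a diagonal argument, we may assume that $dc_n$ converges at every place.

In a faithful representation, the projections onto the weight spaces of $c_n(T)$ are fixed polynomials in $dc_n(\xi)$, for a generic $\xi\in\Lie T$. So at each place $v$, $c_n|_T$ converges to a $\Q_v$-homomorphism $c_v$. By continuity of characters, $c_v$ has the same weights as $c_1$ in every representation. Take $T^\circ=T(\A)\cap H^\circ$. For $t\in D$ we have $c_n(t)\to c(t)$, and $t$ preserves $\nu_n$. So $\mu$ is $c(D)$-invariant, and Theorem \ref{rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
The image of $(c_n)_*\nu_n$ in $X_{G/N}$ is $\bar c_*\sigma$ for every $n$. By Proposition \ref{invariant} and Lemma \ref{lift}, $\mu=(\psi\circ\ell)\mu_J$. This holds for every limit point. So $(c_n)_*\nu_n\to(\psi\circ\ell)\mu_J$ along the whole subsequence of Lemma \ref{poly}, for every $\psi$.

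Let $f\in C_c(X_G)$, and choose $\psi=1$ on $\ell(\operatorname{supp}f)$. By \eqref{ht}, there is $r$ such that $f(c_n(h))\ne0$ forces the $\fk$-component $t$ of $\ell(h)$ to lie in $\Omega_n(r)$. At such $h$, the density of $\Vol(\Omega_n)\nu_n$ with respect to $\mu_{H^\circ}$ is $(1_{\Omega_n}*\varphi)(t)$. This lies in $[0,1]$, and it equals $1$ outside a subset of $\Omega_n(r)$ of volume $o(\Vol\Omega_n)$. Therefore
\[
\frac1{\Vol\Omega_n}\int f\,d(c_n)_*\mu_{H^\circ}=\int f\,d(c_n)_*\nu_n+o(1)\longrightarrow\int f\,d\mu_J.\qedhere
\]
\end{proof}

\section{Examples and Applications}\label{secEx}

\subsection{Real translates}

Let $K\subset G(\A_f)$ be compact open and $\Gamma=G(\Q)\cap K$. Write $H(\R)^0$ for the identity component, and take
\[
H^\circ=H(\A)^+\,H(\R)^0\,(K\cap H(\A_f))\,H(\Q).
\]
Modulo $K$, its orbit is a finite union of $H(\R)^0$-orbits. If the semisimple part of $H$ has no $\R$-anisotropic $\Q$-factor, strong approximation shows that it is the single orbit $H(\R)^0\Gamma/\Gamma$.

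In that case, for $g_n\in G(\R)$, one can take $\gamma_n\in\Gamma$. The measures $(\gamma_n)_*\mu_{H^\circ}$ then project into the closed set $L(\R)^0\Gamma/\Gamma$. Moreover $J\supset L(\R)^0$, because $H\to L/N_L$ is onto. So the projected limit is the Haar measure of $L(\R)^0\Gamma/\Gamma$, and we recover the main theorem of \cite{Zha} for such $H$ and $\Gamma$. Non-congruence lattices, and single real orbits of groups with compact factors, are covered by \cite{Zha}; we do not deduce those cases here.

\subsection{Orders in a fixed field}

\begin{proof}[Proof of Corollary \ref{packets}]
Regard $\K$ as a $\Q$-vector space. Let $G=\PGL(\K)$, and let $H$ be the image of the torus $\K^\times$. The map $g\mapsto g_\infty(\K\cap g_f^{-1}\widehat{\mathcal O}_\K)$ sends $X_G$ properly onto the space of homothety classes of lattices. Choose $g_n\in\GL(\K)(\A_f)$ with $g_n^{-1}\widehat{\mathcal O}_\K=\widehat\Lambda_n$. Then $\mu_{\Lambda_n}$ is the image of $(g_n)_*\mu_{H(\A)}$. The torus $\K^\times$ has no proper non-zero invariant rational subspace. So tightness follows from Theorem \ref{nondiv}, (G2) and Mahler's criterion.

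Along a subsequence, write $g_n\in\delta_n\gamma_nH(\A)$ with $\delta_n$ convergent, and let $L$ be as in Theorem \ref{rational}. The roots of a connected $\Q$-subgroup containing $H$ define a reflexive and transitive relation on the embeddings of $\K$. The Galois group preserves this relation and acts transitively, so it is an equivalence relation. Hence such a subgroup is the image of $\GL_{\K'}(\K)$ for a subfield $\K'$.

Apply this to $\gamma_n^{-1}L\gamma_n$. There are finitely many subfields, each with finitely many automorphisms. So we may assume that $\K'$, and $\gamma_nx\gamma_n^{-1}$ for each $x\in\K'$, are independent of $n$. Then $g_nxg_n^{-1}$ is bounded in $\End(\K)\otimes\A_f$, so a fixed multiple of $x$ lies in every $\mathcal O(\Lambda_n)$. The hypothesis forces $\K'=\Q$, that is, $L=G$. Every limit of $\mu_{\Lambda_n}$ is therefore an $\SL(\K\otimes\R)$-invariant probability measure, and so it is the Haar measure.
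\end{proof}

\begin{thebibliography}{EMMV}

\bibitem[BL]{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem[Dav]{Dav} O.~David, \emph{Shearing in the space of adelic lattices}, arXiv:1909.00053.

\bibitem[DS]{DS} O.~David and U.~Shapira, \emph{Equidistribution of divergent orbits of the diagonal group in the space of lattices}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[dS]{dS} N.~de Saxc\'e, \emph{Non-divergence in the space of lattices}, Groups Geom. Dyn. 17 (2023).

\bibitem[EL1]{EL1} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10, 2010.

\bibitem[EL2]{EL2} M.~Einsiedler and E.~Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, arXiv:2307.04163.

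\bibitem[ELMV]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

\bibitem[EMMV]{EMMV} M.~Einsiedler, G.~Margulis, A.~Mohammadi and A.~Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020).

\bibitem[EMS]{EMS} A.~Eskin, S.~Mozes and N.~Shah, \emph{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. 143 (1996).

\bibitem[GO]{GO} A.~Gorodnik and H.~Oh, \emph{Rational points on homogeneous varieties and equidistribution of adelic periods}, Geom. Funct. Anal. 21 (2011).

\bibitem[Gro]{Gro} F.~Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673, 1997.

\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

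\bibitem[Kot]{Kot} R.~Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).

\bibitem[OAI]{OAI} OpenAI, \emph{Equidistribution of prime-degree torus packets with arbitrary local type}; \emph{Equidistribution of primitive quartic torus packets for arbitrary orders}; \emph{Equidistribution of primitive sextic torus packets}, preprints, 2026, github.com/openai/math.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[RZ]{RZ} R.~Richard and T.~Zamojski, Part 2 of R.~Richard, A.~Yafaev and T.~Zamojski, \emph{Homogeneous dynamics and unlikely intersections}, arXiv:1809.03802.

\bibitem[SZ1]{SZ1} U.~Shapira and C.~Zheng, \emph{Limiting distributions of translates of divergent diagonal orbits}, Compos. Math. 155 (2019).

\bibitem[SZ2]{SZ2} U.~Shapira and C.~Zheng, \emph{Translates of $S$-arithmetic periodic orbits and applications}, arXiv:2107.05017.

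\bibitem[Tom]{Tom} G.~Tomanov, \emph{Orbits on homogeneous spaces of arithmetic origin and approximations}, Adv. Stud. Pure Math. 26 (2000).

\bibitem[Zha]{Zha} R.~Zhang, \emph{Translates of homogeneous measures associated with observable subgroups on some homogeneous spaces}, Compos. Math. 157 (2021).

\end{thebibliography}

\end{document}
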